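\documentclass[12pt,a4paper]{article}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\alg}{\mathrm{alg}}

\begin{document}

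\title{\textbf{\scshape Duality and the local-global principle over function fields of complex surfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Over a number field, Poitou--Tate duality accounts for the failures of the local-global principle and of weak approximation on homogeneous spaces with connected stabilizers (\cite{San}, \cite{Bor}). Similar dualities hold over function fields of $p$-adic curves (\cite{HS}, \cite{HSS}), over function fields of curves over $\CC((t))$ (\cite{CTH}), and over fields such as $\CC((x,y))$ (\cite{Izq}). In all these cases the places are the closed points of a scheme of dimension one. Izquierdo presents his study of $\CC((x,y))$ as a step towards function fields of complex surfaces, for which he notes that a duality theory is lacking. I am not aware that one has appeared since.

Let $K$ be the function field of a smooth projective complex surface $X$, and take all its divisorial valuations as places. We prove duality theorems over $K$ and deduce complete obstructions for homogeneous spaces. These theorems cannot keep their usual shape. Indeed $\Sha^2(K,\mu_n)$ is the $n$-torsion of $\Br X$, whereas $\Sha^1(K,\Z/n\Z)$ vanishes by Bertini's theorem. Our model is instead the classical formula
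\[
\Br X=\Hom(T(X),\Q/\Z),
\]
where $T(X)\subset H_2(X,\Z)$ is the orthogonal of the N\'eron--Severi group (see \cite{Gro}). We extend it to all groups of multiplicative type, with arbitrary ramification. For this we have to control the local conditions on all birational models at once, and the classes supported on curves, whose coefficients depend on the monodromy along the curve. Both reduce to finite data on a single model.

The non-abelian side of the problem is already understood, and we rely on it. Building on the period-index theorem of de Jong \cite{dJ}, Colliot-Th\'el\`ene, Gille and Parimala \cite{CGP} and Borovoi and Kunyavski\u\i\ \cite{BK} expressed the defects of the local-global principle and of weak approximation by abelian Galois cohomology. They also proved these defects finite for connected groups. Type $E_8$ was settled in \cite{dJHS}. Borovoi, Colliot-Th\'el\`ene and Skorobogatov \cite{BCS} showed that a homogeneous space with connected stabilizers has a rational point when its elementary obstruction vanishes. What we add is the duality step, which computes the groups containing these classes and decides whether a locally trivial class is zero. The reciprocity laws of Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS} do not suffice for this over $K$ (Proposition \ref{periods}).

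\subsection*{Organization of the article}

There are three sections. In the first, we attach to each finitely generated Galois module $\Lambda$ a finitely generated abelian group $\Tr(K,\Lambda)$. Its elements are topological $2$-cycles with coefficients in $\Lambda$ on a Zariski open subset of $X$. They are required to have zero intersection with all algebraic curves, and are taken modulo tubes around the boundary divisors.

The second section contains the duality theorems. The main one is the following.

\begin{theorem}[Theorems \ref{duality} and \ref{reductive}]
Let $K$ be the function field of a complex surface.
\begin{itemize}
\item[(i)] For each $K$-group of multiplicative type $S$, there is a perfect pairing
\[
\Sha^2(K,S)\times\Tr(K,\hat S)\to\Q/\Z .
\]
\item[(ii)] Let $G$ be a connected reductive $K$-group, let $1\to F\to\tilde G\to G\to1$ be a flasque resolution, and let $P$ be the toric quotient of $\tilde G$. Then $\Sha^1(K,G)$ is in natural bijection with the dual of the finite group
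\[
\Coker\bigl(\Tr(K,\hat P)\to\Tr(K,\hat F)\bigr).
\]
\end{itemize}
\end{theorem}

We also determine which local classes are global. This gives an exact sequence of Poitou--Tate type (Theorem \ref{PT}).

The third section deals with rational points. A homogeneous space $Y$ determines a group of multiplicative type $S_Y$. If $Y$ has points in all completions, it also determines a character $\rho_Y$ of $\Tr(K,\hat S_Y)$.

\begin{theorem}[Theorems \ref{LG} and \ref{finite}]
Let $Y$ be a homogeneous space of a quasi-trivial $K$-group, with points in all completions of $K$. If its geometric stabilizers are connected or commutative, then $Y(K)\neq\emptyset$ if and only if $\rho_Y=0$. This equivalence fails over $\CC(x,y)$ for certain finite stabilizers of nilpotency class two.
\end{theorem}

The first assertion covers every homogeneous space of a connected linear group with connected stabilizers. The second shows that the obstruction is not the only one for arbitrary rationally connected varieties, and we do not obtain a complete obstruction for those. Finally, Theorem \ref{WA} computes the closure of $G(K)$ in any finite product of local groups.

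\subsection*{Reminders and notation}

\textbf{Abelian groups.} We write $A^D=\Hom(A,\Q/\Z)$. A pairing $A\times B\to\Q/\Z$, with $B$ finitely generated, is \emph{perfect} if it induces an isomorphism $A\cong B^D$. For a group $H$ acting on $A$, the invariants are $A^H$ and the coinvariants are $A_H$.

\medskip\noindent\textbf{Cohomology.} Homology and cohomology of complex varieties are singular, with coefficients in local systems of finite monodromy. For torsion coefficients they agree with \'etale cohomology, by Artin's comparison theorem. We identify $\Q/\Z$ with the roots of unity by the exponential, and omit Tate twists. The absolute Galois group of a field $E$ is $\Gamma_E$.

\medskip\noindent\textbf{Linear groups.} The character module of a group of multiplicative type $S$ is $\hat S$. A torus $F$, with cocharacter lattice $L$, is \emph{flasque} if $H^1(H,L)=0$ for every subgroup $H$ of the Galois group of a splitting field. Equivalently, all the groups $\hat F_H$ are torsion-free. A connected linear group is \emph{quasi-trivial} if its reductive quotient is an extension of a quasi-trivial torus by a simply connected semisimple group. Every connected linear group $G$ in characteristic zero has a \emph{flasque resolution}, that is, a central extension $1\to F\to\tilde G\to G\to 1$ with $F$ a flasque torus and $\tilde G$ quasi-trivial (\cite[\S3]{CT}).

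\subsection*{The fields under study}

Throughout, $K$ is the function field of a complex surface. We denote by $\Omega$ the set of valuations given by prime divisors on smooth projective models of $K$. For $v\in\Omega$, the completion is $K_v$, its valuation ring is $\mathcal O_v$, and its residue field $k(v)$ is the function field of a complex curve. We put
\[
\Sha^q(K,\cdot)=\Ker\Bigl(H^q(K,\cdot)\to\prod_{v\in\Omega}H^q(K_v,\cdot)\Bigr).
\]

The fields $K$ and $K_v$ have cohomological dimension $2$. Period equals index over their finite extensions, and they satisfy Serre's Conjecture II (\cite{dJ}, \cite[\S1]{CGP}, \cite{dJHS}). We use the following known consequences.
\begin{itemize}
\item[(F1)] Torsors under quasi-trivial groups over $K$ or $K_v$ are trivial.
\item[(F2)] Quasi-trivial $K$-groups satisfy weak approximation for finite subsets of $\Omega$ (\cite[\S4]{CGP}, \cite{BK}).
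\item[(F3)] A $K$-gerbe whose band is a connected linear group is neutral if its class in $H^2(K,T)$ vanishes, where $T$ is the toric quotient of the band (\cite[Proposition 5.4]{CGP}).
\item[(F4)] Given a flasque resolution of a connected reductive $K$-group $G$, with $P$ the toric quotient of $\tilde G$, the boundary map is a bijection from $H^1(K,G)$ onto $\Ker(H^2(K,F)\to H^2(K,P))$ (\cite[Th\'eor\`eme 8.4]{CT}).
\end{itemize}

\section{Artin--Verdier duality and transcendental cycles}

\subsection{Good models}

Let $A$ be a $\Gamma_K$-module on which the action factors through a finite quotient.

\begin{definition}
A \emph{good model} for $A$ is a smooth projective model $X$ of $K$ together with a simple normal crossings divisor $D$, possibly empty, such that $A$ extends to a local system on $U=X\setminus D$ and each component of $D$ meets another one.
\end{definition}

Good models exist by resolution of singularities. An isolated component of $D$ is dealt with by blowing up one of its points. We may take $U$ affine and as small as we like, and we may require any finite subset of $\Omega$ to occur among the components of $D$.

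Write $v\in D$ for such a component $D_v$. Let $D_v^\circ$ be the affine curve obtained from $D_v$ by removing the nodes of $D$. The complement $W$ of an open regular neighbourhood of $D$ is a compact oriented $4$-manifold, and a deformation retract of $U$. Its boundary $N$ is a union of circle bundles $N_v$, one for each $v\in D$, glued along tori $T_x$, one for each node $x$. Up to homotopy, $N_v$ is a punctured tubular neighbourhood of $D_v^\circ$. For a finite subset $Z\subset D_v^\circ$, we write $N_{v,Z}$ for the part lying over $D_v^\circ\setminus Z$. Put
\[
H^q_B(K,A)=\varinjlim_V H^q(V,A),\qquad H^q_B(K_v,A)=\varinjlim_Z H^q(N_{v,Z},A),
\]
where $V$ runs through the non-empty Zariski open subsets of $U$.

Let $\Lambda$ be a finitely generated local system and let $J$ be $\Q$ or $\Q/\Z$. Since $J$ is injective, evaluation of cochains on chains gives
\begin{equation}\label{AV}
H^q(U,\Hom(\Lambda,J))=\Hom(H_q(U,\Lambda),J),
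\end{equation}
and likewise on $N_v$ and $T_x$. By Poincar\'e duality, $H_q(U,\Lambda)=H^{4-q}_c(U,\Lambda)$. Thus \eqref{AV} plays the role of the Artin--Verdier pairing.

\subsection{The local conditions}

For $v\in D$, let $I_v$ be the cyclic group of automorphisms of $A$ generated by the monodromy around $D_v$.

\begin{lemma}\label{local}
Let $v\in D$.
\begin{itemize}
\item[(i)] We have $H^2(N_{v,Z},A)=H^1(D_v^\circ\setminus Z,A_{I_v})$, and the map $H^2(N_v,A)\to H^2_B(K_v,A)$ is injective.
\item[(ii)] If $A$ is torsion, then $H^q_B(K,A)=H^q(K,A)$ and $H^q_B(K_v,A)=H^q(K_v,A)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The fibre of $N_{v,Z}$ is a circle, whose cohomology groups are $A^{I_v}$ and $A_{I_v}$. The base is a non-compact surface, so it has no cohomology in degree $2$. The Leray spectral sequence gives the formula. Removing points from a curve induces a surjection on fundamental groups, hence an injection on $H^1$.

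(ii) The first equality is the comparison theorem. Let $j$ and $i$ be the inclusions of $U$ and $D_v^\circ$ in $U\cup D_v^\circ$. Then $H^q(N_{v,Z},A)$ is the hypercohomology of $i^*Rj_*A$ on $D_v^\circ\setminus Z$. By the comparison theorem for $Rj_*$, it can be computed in the \'etale topology. Its limit over $Z$ is therefore the Galois cohomology of the henselization of $K$ at $v$. This field has the same absolute Galois group as $K_v$.
\end{proof}

We shall use the Gysin sequence in the following form. Let $C\subset U$ be a closed curve with singular set $Z$. Removing finitely many points from $U$ does not change its cohomology in degrees at most $2$. Hence there is an exact sequence
\begin{equation}\label{gysin}
H^0(C\setminus Z,A)\to H^2(U,A)\to H^2(U\setminus C,A)\to H^1(C\setminus Z,A).
\end{equation}

\begin{proposition}\label{conditions}
Assume that $A$ is torsion.
\begin{itemize}
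\item[(i)] A class in $H^2(K,A)$ comes from $H^2(U,A)$ if and only if it vanishes over $K_w$ for every prime divisor $w$ of $U$.
\item[(ii)] A class $\alpha\in H^2(U,A)$ vanishes over $K_w$ for every $w\in\Omega$ if and only if it vanishes on $N_v$ for every $v\in D$.
\end{itemize}
\end{proposition}

\begin{proof}
If $w\in\Omega$ has its centre in $U$, the map $H^2(U,A)\to H^2(K_w,A)$ factors through $H^2(\mathcal O_w,A)=H^2(k(w),A)=0$. This proves one direction of (i). For the other, represent the class on some $U\setminus C$. Its residue in \eqref{gysin} vanishes at the generic points of $C$. A class in $H^1$ of a smooth curve with this property is zero.

In (ii), necessity follows from Lemma \ref{local}. Suppose conversely that $\alpha$ vanishes on every $N_v$. By the lemma and the previous paragraph, we need only consider places $w$ centred at a closed point $z$ of $D$. Since $\mathcal O_w$ is henselian, the map $\mathcal O_{X,z}\to\mathcal O_w$ extends to the henselization $\mathcal O_{X,z}^h$. So localization at $w$ factors through
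\[
H^2(U\times_X\operatorname{Spec}\mathcal O^h_{X,z},A)=H^2(U\cap B_z,A),
\]
where $B_z$ is a small ball around $z$. If $z$ is a smooth point of $D$, then $U\cap B_z$ has the homotopy type of a circle, and this group is zero. If $z$ is a node, then $U\cap B_z$ retracts onto $T_z$. This torus lies in some $N_v$, so $\alpha$ vanishes on it.
\end{proof}

\subsection{Classes supported on curves}

Put $H^2_\alg(U,A)=\Ker(H^2(U,A)\to H^2_B(K,A))$. Choose a connected finite \'etale Galois cover $U'\to U$, with group $\Delta$, on which $A$ is constant. For a subgroup $H\subset\Delta$, let $U_H=U'/H$ and let $\pi_H:U_H\to U$ be the projection. Denote by $\NS(U_H)$ the image of $\operatorname{Pic}U_H$ in $H^2(U_H,\Z)$. This group is finitely generated. Note that $H^0(U_H,A)=A^H$.

\begin{proposition}\label{algebraic}
The group $H^2_\alg(U,A)$ is generated by the classes
\[
\pi_{H*}(\ell\cup a),\qquad H\subset\Delta,\quad \ell\in\NS(U_H),\quad a\in A^H .
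\]
\end{proposition}

\begin{proof}
A divisor class on $U_H$ vanishes on the inverse image of a suitable Zariski open subset of $U$. So these classes lie in $H^2_\alg(U,A)$.

Conversely, \eqref{gysin} shows that $H^2_\alg(U,A)$ is generated by the Gysin images of sections $a$ of $A$ on the smooth loci of irreducible curves $C$. After removing finitely many points from $U$, we may assume that $C$ is smooth. Choose a component $C'$ of its inverse image in $U'$, and let $H$ be its stabilizer. Then $C'\to C$ is Galois with group $H$, so $H^0(C,A)=A^H$. Moreover $\pi_H$ maps the divisor $C'/H\subset U_H$ isomorphically onto $C$, and $a$ extends to a section of $A$ on all of $U_H$. By functoriality of Gysin maps, the image of $a$ is $\pi_{H*}([C'/H]\cup a)$.
\end{proof}

\subsection{The group $\Tr(K,\Lambda)$}

Let $\Lambda$ be a finitely generated Galois module. Fix a good model and a cover $U'$ for it. Write $\pi_H^!$ for the transfer in homology. For $c\in H_2(U,\Lambda)$ and $\ell\in\NS(U_H)$, we have an intersection product
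\[
\ell\cap\pi_H^!c\in H_0(U_H,\Lambda)=\Lambda_H .
\]

\begin{definition}
A class $c\in H_2(U,\Lambda)$ is \emph{transcendental} if all these products vanish. The transcendental classes form a subgroup $H_2^\tr(U,\Lambda)$. The group of \emph{tubes} $B(U,\Lambda)$ is the image of $\bigoplus_{v\in D}H_2(N_v,\Lambda)$ in $H_2(U,\Lambda)$.
\end{definition}

\begin{proposition}\label{orthogonal}
Let $J$ be $\Q$ or $\Q/\Z$, and let $A=\Hom(\Lambda,J)$.
\begin{itemize}
\item[(i)] The annihilator of $H_2^\tr(U,\Lambda)$ in $H^2(U,A)$ is $H^2_\alg(U,A)$.
\item[(ii)] For $J=\Q/\Z$, the annihilator of $B(U,\Lambda)$ consists of the classes which vanish over $K_w$ for all $w\in\Omega$.
\item[(iii)] We have $B(U,\Lambda)\subset H_2^\tr(U,\Lambda)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\ell$ run through a finite generating set of each $\NS(U_H)$. By definition, the sequence
\[
0\to H_2^\tr(U,\Lambda)\to H_2(U,\Lambda)\to\bigoplus_{H,\ell}\Lambda_H
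\]
is exact. Apply the exact functor $\Hom(\cdot,J)$. We have $\Hom(\Lambda_H,J)=A^H$, and the transpose of $c\mapsto\ell\cap\pi_H^!c$ is $a\mapsto\pi_{H*}(\ell\cup a)$. So (i) follows from Proposition \ref{algebraic}.

Assertion (ii) follows from Proposition \ref{conditions}(ii) and from \eqref{AV} on the $N_v$. For $J=\Q/\Z$, the annihilator in (i) is contained in the one in (ii). This gives (iii).
\end{proof}

\begin{definition}
We put $\Tr(K,\Lambda)=H_2^\tr(U,\Lambda)/B(U,\Lambda)$.
\end{definition}

This abelian group is finitely generated. By Proposition \ref{orthogonal}(i), it does not depend on $U'$. We shall see that it does not depend on the model either.

\section{Arithmetic duality theorems}

\subsection{Duality for groups of multiplicative type}

\begin{theorem}\label{duality}
Let $S$ be a $K$-group of multiplicative type. The group $\Tr(K,\hat S)$ is independent of the good model, and evaluation on cycles defines a perfect pairing
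\[
\Sha^2(K,S)\times\Tr(K,\hat S)\to\Q/\Z,
\]
functorial in $S$. If $S$ is finite, both groups are finite.
\end{theorem}

\begin{proof}
Put $\Lambda=\hat S$ and $M=\Lambda^D$. Over an algebraically closed extension of $K$, the group $M$ is the torsion subgroup of the points of $S$, and the quotient is uniquely divisible. Hence $H^2(E,S)=H^2(E,M)$ for every extension $E$ of $K$. In particular $\Sha^2(K,S)=\Sha^2(K,M)$.

By Proposition \ref{conditions}(i), each element of $\Sha^2(K,M)$ lifts to $H^2(U,M)$, which is the dual of $H_2(U,\Lambda)$. By Proposition \ref{orthogonal}, the lifts are exactly the characters trivial on $B(U,\Lambda)$, and the lifts of zero are exactly those trivial on $H_2^\tr(U,\Lambda)$. Characters of a subgroup extend to the whole group, so
\[
\Sha^2(K,M)=\bigl(H_2^\tr(U,\Lambda)/B(U,\Lambda)\bigr)^D .
\]

Consider a second good model, with open subset $U_1\subset U$. Restriction from $U$ to $U_1$ preserves the two annihilators of Proposition \ref{orthogonal}. So $H_2(U_1,\Lambda)\to H_2(U,\Lambda)$ preserves transcendental classes and tubes. The induced map on the quotients is dual to the identity of $\Sha^2(K,M)$, hence is an isomorphism. Any two good models can be compared with a third in this way. Functoriality is clear from the construction, and $H_2(U,\Lambda)$ is finite when $\Lambda$ is.
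\end{proof}

The next statement describes the part of $\Tr(K,\Lambda)$ which depends on periods.

\begin{proposition}\label{rank}
Let $K'/K$ be a finite Galois extension with group $\Delta$ which splits $\Lambda$, and let $X'$ be a smooth projective model of $K'$.
\begin{itemize}
\item[(i)] We have $\Tr(K',\Z)=T(X')$ and
\[
\Tr(K,\Lambda)\otimes\Q\cong(T(X')\otimes\Lambda\otimes\Q)^\Delta .
\]
\item[(ii)] Let $F$ be a flasque torus split by $K'$. Then $H_2(U,\hat F)/H_2^\tr(U,\hat F)$ is torsion-free. If $H^2(X',\mathcal O_{X'})=0$, then
\[
\Tr(K,\hat F)=\bigl(H_2(U,\hat F)/B(U,\hat F)\bigr)_\tors .
\]
\end{itemize}
\end{proposition}

\begin{proof}
(i) For the first formula, use the good model $X'$ with empty boundary. Now choose an affine $U$ over which $K'/K$ is unramified, and let $\pi:U'\to U$ be the corresponding cover. The maps $\pi_*$ and $\pi^!$ are the transposes of restriction and corestriction. By Proposition \ref{orthogonal}, they induce maps between $\Tr(K',\Lambda)$ and $\Tr(K,\Lambda)$. Their composites are $|\Delta|$ and $\sum_{g\in\Delta}g$. This gives the second formula.

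(ii) The first quotient embeds in a sum of the torsion-free groups $\hat F_H$. So $\Tr(K,\hat F)$ contains all the torsion of $H_2(U,\hat F)/B(U,\hat F)$. If $H^2(X',\mathcal O_{X'})=0$, then $T(X')$ is finite by the Lefschetz theorem on $(1,1)$-classes, and $\Tr(K,\hat F)$ is finite by (i).
\end{proof}

\subsection{A Poitou--Tate sequence for finite modules}

Let $M$ be a finite Galois module and let $M'=M^D$. A \emph{flag} is a pair $(v,z)$, with $v\in\Omega$ and $z$ a place of $k(v)$ over $\CC$. It determines a two-dimensional local field $K_{v,z}\cong\CC((s))((t))$. Put
\[
\Sha^1_{\mathrm{fl}}(K,M')=\Ker\Bigl(H^1(K,M')\to\prod_{(v,z)}H^1(K_{v,z},M')\Bigr).
\]

Fix a good model for $M$ with $U$ affine. Let $H^2_U(K,M)$ be the group of classes in $H^2(K,M)$ which vanish over $K_w$ for all prime divisors $w$ of $U$. As $U$ shrinks, these groups exhaust $H^2(K,M)$. Let
\[
\mathbb P^2(D,M)\subset\bigoplus_{v\in D}H^2(N_v,M)\subset\bigoplus_{v\in D}H^2(K_v,M)
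\]
be the group of families whose two restrictions to each torus $T_x$ agree. This condition is the reciprocity law at the nodes of $D$.

\begin{theorem}\label{PT}
There is an exact sequence of finite groups
\[
0\to\Tr(K,M')^D\to H^2_U(K,M)\to\mathbb P^2(D,M)\to\Sha^1_{\mathrm{fl}}(K,M')^D\to0 .
\]
\end{theorem}

\begin{proof}
By Proposition \ref{conditions} and Lemma \ref{local}, the group $H^2_U(K,M)$ is the image of $H^2(U,M)$, and its map to $\mathbb P^2(D,M)$ has kernel $\Sha^2(K,M)$. Theorem \ref{duality} gives exactness at the first two terms.

The Mayer--Vietoris sequence of $N$ and the sequence of the pair $(W,N)$ read
\begin{gather*}
\bigoplus_xH^1(T_x,M)\to H^2(N,M)\to\mathbb P^2(D,M)\to0,\\
H^2(U,M)\to H^2(N,M)\to H^3(W,N;M)\to H^3(U,M).
\end{gather*}
The last group is zero because $U$ is an affine surface. So the cokernel we want is that of $\bigoplus_xH^1(T_x,M)\to H^3(W,N;M)$. By Poincar\'e duality on $T_x$ and on $W$, this map is, up to signs, the map $\bigoplus_xH_1(T_x,M)\to H_1(W,M)$ induced by inclusion. Its cokernel is therefore dual to
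\[
\mathcal K=\Ker\Bigl(H^1(U,M')\to\bigoplus_xH^1(T_x,M')\Bigr).
\]

It remains to identify $\mathcal K\subset H^1(K,M')$ with $\Sha^1_{\mathrm{fl}}(K,M')$. A class which vanishes at all flags has zero residue along every curve of $U$, so it extends to $U$. For a node $x\in D_v$ we have $H^1(T_x,M')=H^1(K_{v,x},M')$. Thus the class lies in $\mathcal K$.

Conversely, let $\beta\in\mathcal K$. A flag is centred at a closed point $y$ of $X$, and its rank two valuation ring is henselian. As in Proposition \ref{conditions}, it suffices to show that $\beta$ vanishes on $U\cap B_y$. This is clear if $y\in U$ or if $y$ is a node. For $y\in D_v^\circ$, the restrictions of $\beta$ to the circles around $D_v$ form a section of the local system $M'_{I_v}$. This section vanishes near a node, hence everywhere.
\end{proof}

\subsection{Duality for tori and reductive groups}

\begin{theorem}\label{reductive}
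Let $G$ be a connected reductive $K$-group. Let $1\to F\to\tilde G\to G\to1$ be a flasque resolution and let $P$ be the toric quotient of $\tilde G$. The group
\[
\Coker\bigl(\Tr(K,\hat P)\to\Tr(K,\hat F)\bigr)
\]
is finite, and its dual is in natural bijection with $\Sha^1(K,G)$. If $G$ is a torus, this bijection is a group isomorphism.
\end{theorem}

\begin{proof}
By (F1), a class in $H^1(K_v,G)$ is trivial exactly when its boundary in $H^2(K_v,F)$ is zero. Hence (F4) identifies $\Sha^1(K,G)$ with the kernel of $\Sha^2(K,F)\to\Sha^2(K,P)$. By Theorem \ref{duality}, this kernel is dual to the stated cokernel. For a torus, the boundary map is a homomorphism.

Since $F$ is central, the map $F\to P$ has finite kernel. There is thus a map of Galois modules $\hat F\to\hat P$ whose composite with $\hat P\to\hat F$ is multiplication by some $m>0$. The cokernel is finitely generated and killed by $m$, so it is finite.
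\end{proof}

\section{Arithmetic applications}

\subsection{The local-global principle for connected or commutative stabilizers}

Let $Y$ be a homogeneous space of a connected linear $K$-group $G$, with geometric stabilizer $\bar H$. The quotient stack $[Y/G]$ is a $K$-gerbe. The largest quotient of $\bar H$ of multiplicative type has a canonical $K$-form $S_Y$, and the gerbe determines a class
\[
e(Y)\in H^2(K,S_Y).
\]
This class vanishes over any field in which $Y$ has a point. If $Y(K_v)\neq\emptyset$ for all $v\in\Omega$, then Theorem \ref{duality} turns $e(Y)$ into a character
\[
\rho_Y:\Tr(K,\hat S_Y)\to\Q/\Z .
\]

\begin{theorem}\label{LG}
Assume that $G$ is quasi-trivial and that $\bar H$ is connected or commutative. Then $Y(K)\neq\emptyset$ if and only if $Y(K_v)\neq\emptyset$ for all $v\in\Omega$ and $\rho_Y=0$.
\end{theorem}

\begin{proof}
The conditions are necessary by construction. If they hold, then $e(Y)=0$ by Theorem \ref{duality}. When $\bar H$ is connected, the gerbe $[Y/G]$ is then neutral by (F3). When $\bar H$ is commutative, its $K$-form is the product of $S_Y$ and a vector group. The latter has trivial $H^2$, so the gerbe is again neutral. In both cases there is a $G$-torsor over $K$ with an equivariant map to $Y$. This torsor has a rational point by (F1).
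\end{proof}

\begin{remark}
If $G$ is arbitrary and $\bar H$ is connected, take a flasque resolution and regard $Y$ as a homogeneous space of $\tilde G$. The new stabilizer is an extension of $\bar H$ by a torus, so it is connected, and the theorem applies. Since $\Tr(K,\hat S_Y)$ is finitely generated, the obstruction consists of finitely many elements of $\Q/\Z$.
\end{remark}

\subsection{Dependence on periods}

Here is an explicit example over $K=\CC(x,y)$. It rests on the well-known description of the Brauer group of a product of elliptic curves (see \cite{SZ}). A similar density phenomenon occurs for the quadric bundles of \cite{HPT}.

For $\lambda,\mu\in\CC\setminus\{0,1\}$, consider the elliptic curves
\[
E_\lambda:z^2=x(x-1)(x-\lambda),\qquad E_\mu:w^2=y(y-1)(y-\mu).
\]
The function field $K'$ of $A=E_\lambda\times E_\mu$ has degree $4$ over $K$. Let $Y_{\lambda,\mu}$ be the Weil restriction to $K$ of the $K'$-conic $t_0^2=xt_1^2+yt_2^2$.

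\begin{proposition}\label{periods}
The projective homogeneous space $Y_{\lambda,\mu}$ has points in all completions of $K$, and $\Br K\to\Br Y_{\lambda,\mu}$ is surjective. It has a $K$-point if and only if there is an isogeny $E_\lambda\to E_\mu$ whose restriction to $2$-torsion has kernel and image generated by the respective points $(0,0)$. For fixed $\lambda$, the corresponding values of $\mu$ form a countable dense subset of $\CC$.
\end{proposition}

\begin{proof}
The variety is a form of $(\mathbb P^1)^4$. Its geometric Picard group is a permutation module and its geometric Brauer group is zero. This gives the assertion on Brauer groups.

The functions $x$ and $y$ define classes $a\in H^1(E_\lambda,\Z/2)$ and $b\in H^1(E_\mu,\Z/2)$, Poincar\'e dual to the points $(0,0)$. The class of the conic is the image of $a\cup b\in H^2(A,\Z/2)$. It is locally trivial by Proposition \ref{conditions}. By Proposition \ref{algebraic}, it is trivial exactly when $a\cup b$ lies in the image of $\NS(A)$. The K\"unneth decomposition gives $\NS(A)=\Z^2\oplus\Hom(E_\lambda,E_\mu)$. It identifies $a\cup b$ with the map on $2$-torsion described in the statement. This proves the criterion.

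The set of such $\mu$ is countable, since isogeny classes are. In terms of marked period lattices, it contains the images of the period of $E_\lambda$ under all integral matrices of positive determinant in one class modulo $2$. Up to positive scalars, these matrices are dense in $\mathrm{GL}_2^+(\mathbb R)$. The images are therefore dense in the upper half-plane.
\end{proof}

In particular, no reciprocity law applied to the Brauer group of $Y_{\lambda,\mu}$ can decide whether it has a rational point.

\subsection{Finite stabilizers}

We now show that the hypothesis on $\bar H$ in Theorem \ref{LG} cannot be dropped. The next proposition adapts the discriminant avoidance method of de Jong and Starr \cite{dJS} to finite groups.

\begin{proposition}\label{avoid}
Let $\mathcal E\to\Delta$ be a surjection of finite groups. Suppose that, for some function field $K_1$ of a complex surface, there is a homomorphism $\Gamma_{K_1}\to\Delta$ which does not lift to $\mathcal E$. Then there are a smooth projective complex surface $X$, with function field $K$, and a homomorphism $\varphi:\pi_1(X)\to\Delta$ whose pull-back to $\Gamma_{K_v}$ lifts for every $v\in\Omega$, but whose pull-back to $\Gamma_K$ does not.
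\end{proposition}

\begin{proof}
Choose a linear representation $V$ of $\Delta$ such that $\Delta$ acts freely on $\mathbb P(V)$ outside a closed subset of codimension at least $3$. Let $Q=\mathbb P(V)/\Delta$, and let $Q^\circ$ be the image of the free locus. By Hilbert's Theorem 90, the given homomorphism is induced by a $K_1$-point of $Q^\circ$. Let $\xi$ be its image in the scheme $Q^\circ$. The homomorphism $\Gamma_{\CC(\xi)}\to\Delta$ does not lift. Fields of transcendence degree at most one over $\CC$ have projective Galois groups, so the closure of $\xi$ is a surface.

Embed $Q$ in a projective space and put $c=\dim Q-2$. Choose forms $f_1,\dots,f_c$ of the same degree which give a regular system of parameters at $\xi$. Choose general forms $g_1,\dots,g_c$ of that degree. By Bertini's theorem, the $g_i$ cut out a smooth connected surface contained in $Q^\circ$. The same is then true of the equations
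\[
f_1+tg_1=\dots=f_c+tg_c=0
\]
over the Puiseux field $k=\bigcup_e\CC((t^{1/e}))$. Call this $k$-surface $X$. The quotient map gives $\varphi:\pi_1(X)\to\Delta$. At each divisorial valuation $v$ of $k(X)$ over $k$, the map $\varphi$ factors through the projective group $\Gamma_{k(v)}$, so it lifts locally.

Suppose that it lifts over $k(X)$. It then lifts over the function field of the same surface over some $\CC((t^{1/e}))$. The equations above define a scheme over $\CC[[t^{1/e}]]$ which is smooth at the point $\xi$ of its special fibre. Its local ring there is a discrete valuation ring with residue field $\CC(\xi)$. After completion we get a lift over $\CC(\xi)((t^{1/e}))$, for a suitable coefficient field. The Galois group of this field maps onto $\Gamma_{\CC(\xi)}$, and this surjection has a section. Hence $\Gamma_{\CC(\xi)}\to\Delta$ lifts, a contradiction.

Finally, $k$ is algebraically closed of characteristic zero and has the cardinality of the continuum. So it is isomorphic to $\CC$.
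\end{proof}

\begin{theorem}\label{finite}
For each prime $p$, there is a homogeneous space $Y$ of a simply connected semisimple group over $\CC(x,y)$ with the following properties: its geometric stabilizer is a $p$-group of class two, it has points in all completions, $\rho_Y=0$, and it has no rational point.
\end{theorem}

\begin{proof}
Let $\chi_1,\chi_2,\psi_1,\psi_2$ be the coordinate characters of $(\Z/p)^4$. Let $\mathcal E$ be the central extension of this group by $(\Z/p)^3$ with classes
\begin{equation}\label{cups}
\psi_1\cup\chi_1,\qquad\psi_1\cup\chi_2,\qquad\psi_1\cup\psi_2-\chi_1\cup\chi_2 .
\end{equation}
The pair $(\chi_1,\chi_2)$ gives a surjection $\mathcal E\to\Delta=(\Z/p)^2$. Its kernel $H$ is the product of $(\Z/p)^2$ and a Heisenberg group, and $[H,H]$ is the third central factor. The extension $\mathcal E/[H,H]\to\Delta$ splits, since the first two classes in \eqref{cups} vanish on the subgroup $\psi_1=\psi_2=0$.

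The homomorphism $\Gamma_{\CC(x,y)}\to\Delta$ given by the Kummer characters of $x$ and $y$ does not lift to $\mathcal E$, even over $\CC((x))((y))$. Indeed, over that field $\chi_1,\chi_2$ form a basis of $H^1(\cdot,\Z/p)$, the cup product is non-degenerate, and $\chi_1\cup\chi_2\ne0$. A lift would give characters $\psi_1,\psi_2$ for which the three classes \eqref{cups} vanish. The first two force $\psi_1=0$, and the third is then non-zero.

Take $K$ and $\varphi$ as in Proposition \ref{avoid}. We use the standard homogeneous space attached to an embedding problem (\cite{PS}). Embed $\mathcal E$ in some $\mathrm{SL}_m$, and let $Y_0$ be the twist of $\mathrm{SL}_m/H$ by $\varphi$, for the right action of $\Delta$. Its gerbe is the gerbe of lifts of $\varphi$. As $\mathrm{SL}_m$-torsors over fields are trivial, $Y_0$ has a point over an extension of $K$ exactly when $\varphi$ lifts there. So $Y_0$ has points in all the $K_v$ and none in $K$. The class $e(Y_0)$ is the pull-back of the class of $\mathcal E/[H,H]$, hence is zero.

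Write $K$ as a finite extension of $\CC(x,y)$, and let $Y$ be the Weil restriction of $Y_0$. It is a homogeneous space of the Weil restriction of $\mathrm{SL}_m$, and its geometric stabilizer is a power of $H$. Extensions of divisorial valuations are divisorial, so $Y$ has points in all completions. It has no rational point, and $e(Y)=0$ by Shapiro's lemma.
\end{proof}

\subsection{Weak approximation}

Let $G$ be a connected linear $K$-group with flasque resolution $1\to F\to\tilde G\to G\to1$, and let $\Sigma\subset\Omega$ be finite. Choose a good model for $\hat F$ such that every element of $\Sigma$ is a component of $D$. Shrink the $N_v$ slightly so that they are disjoint, and put $N_\Sigma=\coprod_{v\in\Sigma}N_v$.

Consider the classes in $H_2(U,N_\Sigma;\hat F)$ which have a non-zero multiple in the image of $H_2^\tr(U,\hat F)$. Let $\Tr_\Sigma(K,\hat F)$ be the quotient of this group by the image of $B(U,\hat F)$.

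\begin{theorem}\label{WA}
Let $\overline{G(K)}$ be the closure of $G(K)$ in $\prod_{v\in\Sigma}G(K_v)$. There is an exact sequence
\[
1\to\overline{G(K)}\to\prod_{v\in\Sigma}G(K_v)\to\Tr_\Sigma(K,\hat F)^D\to\Tr(K,\hat F)^D\to0 .
\]
In particular, $G$ satisfies weak approximation at $\Sigma$ if and only if $\Tr_\Sigma(K,\hat F)=\Tr(K,\hat F)$.
\end{theorem}

\begin{proof}
Write $\Lambda=\hat F$, let $L$ be the dual lattice, and put $M=L\otimes\Q/\Z$.

\emph{Step 1.} By (F1), the boundary maps $G(E)\to H^1(E,F)$ are surjective for $E=K$ and $E=K_v$. The image of $\prod_\Sigma\tilde G(K_v)$ in $\prod_\Sigma G(K_v)$ is open, and it lies in $\overline{G(K)}$ by (F2). As in \cite{CGP} and \cite{BK}, it follows that $\overline{G(K)}$ is normal, with quotient
\[
A_\Sigma=\Coker\Bigl(H^1(K,F)\to\prod_{v\in\Sigma}H^1(K_v,F)\Bigr).
\]
It therefore suffices to construct an exact sequence
\begin{equation}\label{goal}
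0\to\Tr(K,\Lambda)\to\Tr_\Sigma(K,\Lambda)\to A_\Sigma^D\to0 .
\end{equation}

\emph{Step 2.} We compute the torsion of $H^2_B(K_v,L)$ and of $H^2_B(K,L)$.

The torsion subgroup of $L_{I_v}$ is $\hat H^{-1}(I_v,L)$. Since $I_v$ is cyclic, this is isomorphic to $H^1(I_v,L)=0$. The cokernel of $H^1(D_v^\circ,L_{I_v})\to H^1(D_v^\circ\setminus Z,L_{I_v})$ embeds in a sum of copies of $L_{I_v}$, so it is torsion-free. By Lemma \ref{local},
\[
H^2_B(K_v,L)_\tors=H^2(N_v,L)_\tors .
\]

Let $C$ be a smooth connected locally closed curve in $U$, on which $L$ has monodromy group $H$. Inflation and restriction show that the torsion of $H^1(C,L)$ is $H^1(H,L)=0$. By \eqref{gysin}, every torsion class in $H^2_B(K,L)$ thus extends to $U$. Let $\mathcal H\subset H^2(U,L)$ be the annihilator of $H_2^\tr(U,\Lambda)$. By Proposition \ref{orthogonal}(i) with $J=\Q$, it consists of the classes whose image in $H^2_B(K,L)$ is torsion. Hence $\mathcal H$ surjects onto $H^2_B(K,L)_\tors$.

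In particular, $H^2_B(E,L)_\tors$ is finite for $E=K$ and for $E=K_v$, $v\in\Sigma$.

\emph{Step 3.} For these fields $E$, the natural maps
\[
H^1(E,M)\to H^1(E,F),\qquad H^1(E,M)\to H^2_B(E,L)_\tors
\]
are surjective with divisible kernels. For the first map, this holds because $F(\bar E)/M$ is uniquely divisible. For the second, use the sequence $0\to L\to L\otimes\Q\to M\to0$. Both targets have finite exponent, so both are the quotient of $H^1(E,M)$ by its maximal divisible subgroup. These identifications commute with localization. Therefore
\[
A_\Sigma=\Coker\bigl(\mathcal H\to H^2(N_\Sigma,L)_\tors\bigr).
\]

\emph{Step 4.} By the universal coefficient theorem, the dual of $H^2(N_\Sigma,L)_\tors$ is $H_1(N_\Sigma,\Lambda)_\tors$. Explicitly, represent a torsion class by an integral cycle $\gamma$, and write $\gamma=\partial b$ with $b$ a rational $2$-chain in $N_\Sigma$. The reduction $\bar b$ is a cycle with coefficients in $\Lambda\otimes\Q/\Z$. The character attached to $\gamma$ is evaluation on $\bar b$.

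We also have $H^2(U,L)^D=H_2(U,\Lambda\otimes\Q/\Z)$. The group $H^2(U,L)/\mathcal H$ is free, and its $\Q$-dual is $H_2^\tr(U,\Lambda)\otimes\Q$. So the characters of $H^2(U,L)$ trivial on $\mathcal H$ are exactly the reductions of rational transcendental classes.

Consequently, $\gamma$ lies in $A_\Sigma^D$ if and only if there are a rational transcendental cycle $z$ and a rational $3$-chain $y$ in $U$ such that
\begin{equation}\label{chain}
c=b-z-\partial y
\end{equation}
is integral. In that case $c$ is a relative cycle with boundary $\gamma$, whose rational class is that of $-z$. So it defines an element of $\Tr_\Sigma(K,\Lambda)$. Conversely, an integral relative cycle $c$ representing an element of $\Tr_\Sigma(K,\Lambda)$ satisfies \eqref{chain} for some such $z$ and $y$ and some rational chain $b$ in $N_\Sigma$. Its boundary is then torsion and lies in $A_\Sigma^D$.

The boundary map thus sends $\Tr_\Sigma(K,\Lambda)$ onto $A_\Sigma^D$. By the homology sequence of the pair $(U,N_\Sigma)$, its kernel consists of the elements of $H_2(U,\Lambda)/B(U,\Lambda)$ which have a non-zero multiple in $\Tr(K,\Lambda)$. By Proposition \ref{rank}(ii), this kernel is $\Tr(K,\Lambda)$. This proves \eqref{goal}.
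\end{proof}

\end{document}
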